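# Elliptic representations and the monodromy of orthogonal and unitary towers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dat showed that the cohomology complex of the Drinfeld and Lubin–Tate towers realizes the Langlands parameter of every elliptic representation of $GL_m$, monodromy included. We prove a corresponding theorem for the basic local Shimura varieties of $SO_{2n+1}$ and $U_n$ attached to the standard cocharacter. It covers all discrete series, their Aubert duals, and intermediate families of elliptic representations defined by a stability condition. We determine the Weil group action, the monodromy, the Lefschetz operator and the cohomological degrees.

## 1. Introduction

Let $K$ be a finite extension of $\mathbb Q_p$. Fix $\ell\ne p$ and an isomorphism $\overline{\mathbb Q}_\ell\simeq\mathbb C$. If $R\Gamma_c$ is the cohomology complex of the Drinfeld tower and $\pi$ is an elliptic representation of $GL_m(K)$, then
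$$\mathcal H^*R\mathrm{Hom}_{GL_m(K)}(R\Gamma_c,\pi)\simeq JL(\pi)\otimes\sigma(\pi)|\cdot|^{(m-1)/2}.$$
This is the main theorem of [D1], where it is conditional. Dat removed the hypotheses in [D2]. In [D3] he showed that a Lefschetz operator acts precisely where the monodromy vanishes.

The problem of extending this to other pairs of inner forms is raised in [D1], and again in [RV, §7]. For supercuspidal parameters, which have no monodromy, it amounts to the Kottwitz conjecture, known in many cases (for instance [BMN]). For a general discrete parameter, Hansen, Kaletha and Weinstein [HKW] compute the alternating sum of the cohomology modulo non-elliptic terms, without the Weil group action.

We treat two families. Let $G$ and $J$ be the two pure inner forms, in either order, of

- $SO_{2n+1}$, in which case we put $K'=K$ and $d=2n-1$; or
- $U_n$ for a quadratic extension $K'/K$, in which case we put $d=n-1$.

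Put $W=W_{K'}$, and write $\tau^*$ for the dual, respectively the conjugate dual, of $\tau$. Let $R\Gamma_c$ now be the cohomology complex of the basic tower attached to the standard representation of the dual group. This tower has dimension $d$, carries an action of $G(K)\times J(K)$, and has a period map to a quadric or a projective space. The Chern class of the tautological line bundle gives a Lefschetz operator $u:R\Gamma_c\to R\Gamma_c[2](1)$. Define
$$H(\pi,\rho)=\mathcal H^*R\mathrm{Hom}_{G(K)\times J(K)}\big(R\Gamma_c[d](d/2),\ \pi^\vee\boxtimes\rho\big).$$
This is a graded representation of $W$, with monodromy $N$ and the operator $u$.

Let $\phi=\bigoplus_{i=1}^r\phi_i$, with $\phi_i=\sigma_i\boxtimes S_{a_i}$, be a discrete parameter. Its packet, over both groups, consists of discrete series $\pi_\epsilon$ indexed by $\epsilon\in\{\pm1\}^r$. Let $e_i$ be the sign change in the $i$-th place. For $\sigma=\sigma_i$ and integers $b<a$ of the parity of $a_i$, define the *segment*
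$$\Delta_\sigma(b,a)=\sigma|\cdot|^{(b+1)/2}\oplus\sigma|\cdot|^{(b+3)/2}\oplus\dots\oplus\sigma|\cdot|^{(a-1)/2}.$$
We call the pair $\sigma|\cdot|^{(b\pm1)/2}$ the *link* $b$. The semisimplification of $\phi$ is $\varphi=\bigoplus\Delta_{\sigma_i}(-a_i,a_i)$.

A *stability* is a real function $\theta$ on the constituents of these segments such that $\theta(\tau^*)=-\theta(\tau)$. We extend it additively to direct sums. An irreducible $\pi$ with semisimple parameter $\varphi$ is *$\theta$-discrete* if $\theta$ is positive on the parameter of $\tau$ whenever $\tau\boxtimes\pi'$ occurs in a Jacquet module of $\pi$ for a maximal parabolic. The *walls* are the hyperplanes
$$\theta(\Delta_{\sigma_i}(b,a_i))=0,\qquad 0\le b<a_i.$$

For $\theta$ off the walls, let $\phi_i^\theta$ be the following graded representation of $W$ with Lefschetz operator. Its semisimplification is $\Delta_{\sigma_i}(-a_i,a_i)$. Across the link $b$:

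- if $\theta(\Delta_{\sigma_i}(b,a_i))>0$, then $N$ is bijective and the two constituents have the same degree;
- otherwise $u$ is bijective, and the degree drops by $2$ as the exponent increases.

Finally, its degrees are symmetric about $0$.

**Theorem A.** *Let $\phi$ be discrete and let $\theta$ lie on no wall.*

1. *For each $\epsilon$ there is exactly one $\theta$-discrete representation $\pi^\theta_\epsilon$ congruent to $\pm\pi_\epsilon$ modulo properly induced representations. These are all the $\theta$-discrete representations.*
2. *If $\pi_\epsilon$ belongs to $G$ and $\pi_{\epsilon'}$ to $J$, then, compatibly with $W$, $u$ and the grading,*
$$H(\pi^\theta_\epsilon,\pi^\theta_{\epsilon'})\simeq\begin{cases}(\phi_i^\theta)^\vee&\text{if }\epsilon'=\epsilon e_i,\\0&\text{otherwise.}\end{cases}$$

The stability $\theta(\sigma|\cdot|^z)=z\dim\sigma$ gives Casselman's criterion. Hence:

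**Corollary.** *For discrete series, $R\mathrm{Hom}(R\Gamma_c,\pi_\epsilon^\vee\boxtimes\pi_{\epsilon'})$ vanishes unless $\epsilon'=\epsilon e_i$ for some $i$. In that case it is concentrated in degree $-d$ and equals $\phi_i^\vee|\cdot|^{d/2}$, with its full monodromy.*

The opposite chamber gives the Aubert duals. More generally, one may choose for each $i$ whether $S_{a_i}$ is carried by $N$ or by $u$, and some chamber realizes the resulting Arthur parameter. A supercuspidal $\pi_\epsilon$ is $\theta$-discrete for every $\theta$, like a representation of a division algebra.

For $GL_m$, every elliptic representation is $\theta$-discrete for some $\theta$ (§4.1), and the analogue of Theorem A is the theorem of [D2, D3]. That theorem is one of our inputs. The others are the endoscopic classification, with its usual dependence on the twisted weighted fundamental lemma, and [FS, HHS, HKW, DHKZ].

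Theorem A does not cover every pair of irreducible representations. The space $H(\pi,\rho)$ vanishes when the semisimple parameters differ. We do not determine it for pairs with the same parameter that are not $\theta$-discrete for a common $\theta$.

The method is to divide the category of sheaves on $\mathrm{Bun}_G$ by the Eisenstein series on which $\theta$ is positive. The quotient is semisimple, and the $H(\pi,\rho)$ become the matrix coefficients of a Hecke operator. Parabolic induction relates the quotients for groups of different ranks. By adding two large summands to $\phi$, we can then read $N$ and $u$ on a linear group.

The stabilities are modelled on King's [Ki], and Proposition 3.2.1 on the quantization theorem of Teleman and Halpern-Leistner [HL]. Enlarging a parameter by Jordan blocks is a technique of Mœglin and Tadić [MT].

Section 2 is an example. Section 3 constructs the quotient, Section 4 proves part 1 of Theorem A, and Section 5 proves part 2. One geometric lemma is deferred to the appendix.

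## 2. The example of the half-plane

Take $G=D^\times/K^\times$, with $D$ the quaternion algebra, $J=PGL_2$, and $\phi=S_2$. The normalized complex attached to the trivial representation of $G$ is that of the half-plane. Its cohomology is
$$\mathrm{St}\otimes|\cdot|^{1/2}\ \oplus\ \mathbf 1\otimes|\cdot|^{-1/2}[-1].$$
There are two chambers.

For $\theta(|\cdot|^{1/2})>0$ we kill the principal series with quotient $\mathbf 1$. Then $\mathbf 1[-1]\simeq\mathrm{St}$, and the complex becomes $\mathrm{St}$ tensored with a two-dimensional space in degree $0$, on which $N$ acts.

In the other chamber we kill the other principal series. Then $\mathrm{St}\simeq\mathbf 1[1]$, and the complex becomes $\mathbf 1$ tensored with a space in degrees $\pm1$, on which $u$ acts.

## 3. Stability conditions on $\mathrm{Bun}_{\mathbf G}$

In this section $\mathbf G$ is any quasi-split reductive group over $K$, and $\varphi$ is a semisimple parameter with centralizer $H_\varphi$.

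### 3.1. Sheaves and Eisenstein series

**3.1.1.** *Finite sheaves.* We use $\overline{\mathbb Q}_\ell$-sheaves as in [FS] and [HHS], with the six operations of [Sc]. Let $j$ be the inclusion of the semistable locus. A *representation* means a complex of smooth representations of the groups $\mathbf G_b(K)$, $b$ basic, with total cohomology of finite length.

A sheaf is *finite* if it has finitely many nonzero stalks, each of finite length. Equivalently, it is compact and universally locally acyclic. Finite sheaves decompose according to their Fargues–Scholze parameters. Let $\mathcal D$ be the summand for $\varphi$. It is stable under the Hecke operators $T_V$ [FS, IX.2].

Complete the stack of parameters along its fibre over $\varphi$. The maximal ideal of $\varphi$ acts nilpotently on each object of $\mathcal D$. So the spectral action [FS, X.1] extends to direct summands of the bundles $\mathcal V$ on this completion. In particular, line bundles act by equivalences commuting with the $T_V$. Every character of $H_\varphi$ comes from such a line bundle, by lifting idempotents from the closed point $BH_\varphi$.

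**3.1.2.** *Degrees.* Let $P$ be a parabolic with Levi subgroup $M$ and opposite $\bar P$. Unless it is written as a sum, an argument $Z$ of the normalized functor $\mathrm{Eis}_P=\mathrm{Eis}_{P!}$ will be a finite sheaf on one component of $\mathrm{Bun}_M$, with one parameter $\psi$ inducing $\varphi$. There are finitely many such $\psi$.

The component defines $\deg Z\in\mathfrak a_M/\mathfrak a_{\mathbf G}$. For $P$ maximal this space is a line, oriented by the coroots in the radical of $P$. We normalize degrees so that reductions violating semistability have positive degree.

**Fact 3.1.3** ([HHS], main theorem and §2.2). *The functors $\mathrm{Eis}_P$ are transitive, preserve finite sheaves, and are left adjoint to the constant terms $\mathrm{CT}_{\bar P!}$.*

*Let $b$ be non-basic, with Harder–Narasimhan parabolic $Q$. Then $Y\mapsto\mathrm{Eis}_Qj_!Y$ identifies representations of $\mathbf G_b(K)$ with finite sheaves supported at $b$. The functor $Y\mapsto\mathrm{Eis}_{\bar Q}j_!Y$ is left adjoint to the stalk at $b$. It has the same stalk at $b$, and is supported on generizations of $b$.*

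For $P$ maximal, the adjunction and the definition of semistability give the following, where $r_{\bar P}$ is the normalized Jacquet functor:
$$j^*\mathrm{Eis}_PZ=0\quad\text{if }\deg Z>0,\tag{1}$$
$$\mathrm{Hom}^*(\mathrm{Eis}_PZ,j_!X)=\begin{cases}0&\text{if }\deg Z<0,\\ \mathrm{Hom}^*(Z,j_!r_{\bar P}X)&\text{if }\deg Z=0.\end{cases}\tag{2}$$
In degree $0$ one also has $\mathrm{Eis}_Pj_!=j_!\mathrm{Ind}_P$.

**Lemma 3.1.4** (proved in the appendix).

1. *$\mathrm{Eis}_PZ$ lies in $\mathcal D$.*
2. *$T_V\mathrm{Eis}_PZ$ has a finite Weil-equivariant filtration with associated graded $\mathrm{Eis}_PT_{V|\hat M}Z$.*
3. *If $L$ is the action of the line bundle attached to a character $\chi$ of $H_\varphi$, then $L\,\mathrm{Eis}_PZ\simeq\mathrm{Eis}_PZ_1$. Here $Z_1$ has parameter $\psi$, and its degree is that of $Z$ translated by the restriction of $\chi$ to $Z(\hat M)^{W_K}$, up to a universal sign.*

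**Lemma 3.1.5.** *For $\mathcal F\in\mathcal D$, the cone of $j_!j^*\mathcal F\to\mathcal F$ is a finite extension of objects $\mathrm{Eis}_PZ$ with $P$ maximal and $\deg Z>0$. For each of them there is $Z'$, with the same parameter and component as $Z$, such that $\mathrm{Hom}^*(\mathrm{Eis}_{\bar P}Z',\mathcal F)\ne0$.*

*Proof.* The cone is an extension of objects $\mathrm{Eis}_Qj_!Y$, where $Y$ is a nonzero summand, with one parameter, of a non-basic stalk of $\mathcal F$. Choose a maximal $P\supset Q$. Take $Z=\mathrm{Eis}_{Q\cap M}j_!Y$ and $Z'=\mathrm{Eis}_{\bar Q\cap M}j_!Y$, and apply Fact 3.1.3. ∎

### 3.2. The quotient category

Fix $\theta\in X^*(H_\varphi)\otimes\mathbb R$. For each $\psi$, restriction to $Z(\hat M)^{W_K}$ gives $\theta_\psi\in\mathfrak a_M/\mathfrak a_{\mathbf G}$.

A representation $X$ is *$\theta$-tempered* if $\theta_\psi\ge0$ for every maximal $P$ and every $\psi$ occurring in $r_PX$. An irreducible one is *$\theta$-discrete* if all these inequalities are strict.

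For the groups of §1, $X^*(H_\varphi)\otimes\mathbb R$ has a basis given by the determinants of the multiplicity spaces of the $\sigma|\cdot|^z$, $z>0$. We thus recover the earlier definition.

Let $\mathcal N_\theta$ be the thick subcategory of $\mathcal D$ generated by the $\mathrm{Eis}_PZ$ with $P$ maximal and $\theta_\psi>0$. Define $\mathcal N'_\theta$ in the same way with $\theta_\psi\ge0$. Put
$$\overline{\mathcal D}=\mathcal D/\mathcal N_\theta.$$
Hecke operators act on $\overline{\mathcal D}$ by Lemma 3.1.4. We omit $j_!$ when working in $\overline{\mathcal D}$.

**Proposition 3.2.1.** *If $X$ is any representation and $Y$ is $\theta$-tempered, then $\mathrm{Hom}^*(X,Y)\to\mathrm{Hom}^*_{\overline{\mathcal D}}(X,Y)$ is bijective.*

*Proof.* Choose an integral $\theta'$ having the same signs as $\theta$ for all maximal $P$ and all $\psi$. Let $L$ be the equivalence of Lemma 3.1.4(3) that translates degrees by $\theta'_\psi$. For $k\ge1$ consider
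$$X_k=L^{-k}j_!j^*L^kj_!X\longrightarrow j_!X,$$
with cone $C_k$.

Apply Lemma 3.1.5 to $L^kj_!X$, and then apply $L^{-k}$. We find that $C_k$ is an extension of objects $\mathrm{Eis}_PZ$ with $\deg Z+k\theta'_\psi>0$. Moreover $\mathrm{Hom}^*(\mathrm{Eis}_{\bar P}Z',j_!X)\ne0$ for some $Z'$ of the same degree as $Z$. By (2) for $\bar P$, this forces
$$\deg Z\le0,\qquad\text{and hence}\qquad\theta_\psi>0.\tag{3}$$
Thus $C_k\in\mathcal N_\theta$. Also $\mathrm{Hom}^*(C_k,j_!Y)=0$, by (2) and the hypothesis on $Y$.

If $\mathcal F\in\mathcal N_\theta$, then $j^*L^k\mathcal F=0$ for $k\gg0$, by (1). So $\mathrm{Hom}^*(X_k,\mathcal F)=0$ for $k\gg0$.

A map $j_!X\to j_!Y$ factoring through $\mathcal N_\theta$ therefore vanishes on some $X_k$. It then factors through $C_k$, so it is zero. This proves injectivity.

A morphism in $\overline{\mathcal D}$ is a diagram $j_!X\to\mathcal G\leftarrow j_!Y$ whose second arrow has cone in $\mathcal N_\theta$. For $k\gg0$, the map $X_k\to\mathcal G$ lifts to $j_!Y$, and the lift extends to $j_!X$. Since $X_k\to j_!X$ is invertible in $\overline{\mathcal D}$, the extension represents the given morphism. ∎

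**Corollary 3.2.2.** *Let $\pi$ be $\theta$-discrete and $\rho$ be $\theta$-tempered. Let $V$ be the standard representation or its dual. Assume that $\mathbf G$ is odd orthogonal or unitary, or that $\mathbf G=GL_m$ and $\pi$ lies in degree $0$. Then*
$$\mathrm{Hom}^*(j^*T_Vj_!\pi,\rho)=\mathrm{Hom}^*_{\overline{\mathcal D}}(T_V\pi,\rho).$$

*Proof.* It suffices to show that the objects $\mathrm{Eis}_PZ$ given by Lemma 3.1.5 for $T_Vj_!\pi$ lie in $\mathcal N_\theta$. By adjunction and Lemma 3.1.4(2), $\mathrm{Hom}^*(\mathrm{Eis}_{\bar P}Z'',j_!\pi)\ne0$ for some summand $Z''$ of $T_{V^\vee|\hat M}Z'$.

We claim that $\deg Z''\ge0$. In the classical cases, the isotropic subbundle has degree at least $1$, and the modification changes this by at most $1$. For $GL_m$ there are two cases. In total degree $1$, the subbundle has degree at least $1$ and loses at most $1$. In total degree $-1$, it has degree at least $0$ and cannot lose any.

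By (2), $\deg Z''=0$ and $\psi$ occurs in $r_P\pi$. Hence $\theta_\psi>0$. ∎

### 3.3. Extensions and semisimplicity

For discrete series, the next lemma is Meyer's theorem [Me]. The proof adapts a known argument using Aubert's complex.

**Lemma 3.3.1.** *Two $\theta$-discrete representations have no higher extensions in the category with fixed central character.*

*Proof.* Call them $\pi$ and $\rho$, and let $k$ be the corank of the cuspidal support of $\pi$. There is an exact sequence
$$0\to\pi\to C^1\to\dots\to C^k\to\hat\pi\to0,$$
where $C^i$ is the sum of the $\mathrm{Ind}_Qr_Q\pi$ over standard $Q$ of corank $i$ [Au, Thm. 3.6].

The modules $r_Q\pi$ and $r_{\bar Q}\rho$ have no parameter in common, since $\theta$ has opposite signs on them. So $\mathrm{Ext}^*(C^i,\rho)=0$, and $\mathrm{Ext}^i(\pi,\rho)=\mathrm{Ext}^{i+k}(\hat\pi,\rho)$. This vanishes for $i>0$, because $\hat\pi$ has projective dimension $k$ [SS, III.3]. ∎

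Call $\theta$ *regular* if no basic form of a proper Levi subgroup has a $\theta$-discrete representation whose parameter $\psi$ induces $\varphi$ and satisfies $\theta_\psi=0$.

**Proposition 3.3.2.**

1. *$\mathcal D$ is generated by $\mathcal N'_\theta$ and the objects $j_!X$.*
2. *If $\theta$ is regular, then $\mathcal N'_\theta=\mathcal N_\theta$, and every irreducible $\theta$-tempered representation is $\theta$-discrete. Neither $\mathcal N_\theta$ nor these representations change under small variations of $\theta$.*
3. *If moreover the centre is anisotropic, every object of $\overline{\mathcal D}$ is a finite sum of shifts of $\theta$-discrete representations. The only graded morphisms between these representations are the scalars.*

*Proof.* (1) Take $Q,Y$ as in Fact 3.1.3, with $Y$ having one parameter. One of $\mathrm{Eis}_Qj_!Y$ and $\mathrm{Eis}_{\bar Q}j_!Y$ lies in $\mathcal N'_\theta$. They differ by a sheaf supported on proper generizations of $b$. Conclude by induction on $b$.

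Before proving (2) and (3), we note a consequence of (1):

(∗) If $\mathcal F\in\mathrm{Ind}\,\mathcal D$ is nonzero and right orthogonal to $\mathcal N'_\theta$, then $j^*\mathcal F\ne0$, and all irreducible subquotients of its cohomology are $\theta$-discrete.

The last assertion follows from second adjointness and the exactness of Jacquet functors.

(2) By [Ne, Lemma 2.2], it suffices to show that any $\mathcal F\in\mathrm{Ind}\,\mathcal D$ right orthogonal to $\mathcal N_\theta$ is right orthogonal to $\mathcal N'_\theta$. Otherwise there is a proper $Q$, with Levi subgroup $M$ and a parameter $\psi$ satisfying $\theta_\psi=0$, such that $\mathrm{Hom}^*(\mathrm{Eis}_Q-,\mathcal F)$ is nonzero at $\psi$. Choose $Q$ minimal with this property.

This functor kills the category $\mathcal N'_\theta$ of $M$. Indeed, generators with positive relative value of $\theta$ induce into $\mathcal N_\theta$, and those with value zero are excluded by minimality. Apply (∗) to the ind-object representing the functor. It yields a $\theta$-discrete representation of a form of $M$, contradicting regularity.

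Let $\pi$ be irreducible and $\theta$-tempered. If it is not $\theta$-discrete, it receives a nonzero map from an induced representation in $\mathcal N'_\theta=\mathcal N_\theta$. This contradicts Proposition 3.2.1.

For $\theta_1$ near $\theta$ we have $\mathcal N_\theta\subset\mathcal N_{\theta_1}\subset\mathcal N'_\theta$. Likewise $\theta$-discrete implies $\theta_1$-discrete, which implies $\theta$-tempered.

(3) By Lemma 3.3.1, the cohomology in (∗) is a direct sum of $\theta$-discrete representations. Since projective dimensions are finite, the same lemma shows that one of them maps nontrivially to a shift of $j^*\mathcal F$. So they generate $\mathcal D$ together with $\mathcal N_\theta$. Their morphisms are given by Proposition 3.2.1 and Lemma 3.3.1. ∎

## 4. Elliptic representations and correspondences

Let $T$ be the Hecke operator of the standard representation. The universal Weil–Deligne representation splits into generalized isotypic parts, so
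$$T=\bigoplus_\tau F_\tau\otimes\tau,$$
where $\tau$ runs over the constituents of $\varphi$. The operator $N$ raises exponents by $1$, and $u$ lowers them by $1$. If $\tau$ has multiplicity one in $\varphi$, then $F_\tau$ comes from a line bundle and is an equivalence.

### 4.1. Linear groups

Let $\Delta$ be a segment of dimension $m$. For a subsum $\Delta'\subset\Delta$ put
$$\theta^\circ(\Delta')=\theta(\Delta')-\frac{\dim\Delta'}m\,\theta(\Delta).$$
Assume this is nonzero for all proper nonzero $\Delta'$. For a link $e$ of $\Delta$, let $\Delta_{>e}$ be the part of $\Delta$ above it. Call $e$ *positive* if $\theta^\circ(\Delta_{>e})>0$.

By [Ze, §2], the irreducible representations of $GL_m(K')$ with parameter $\Delta$ correspond to the orientations of the links. The minimal Jacquet module is the sum of the compatible orderings, each occurring once. Let $\delta$ be the representation in which the higher exponent comes first exactly at the positive links. Every initial part $\Delta'$ of such an ordering satisfies
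$$\theta^\circ(\Delta')=\sum_e|\theta^\circ(\Delta_{>e})|,\tag{4}$$
where $e$ runs over the links separating $\Delta'$ from its complement. So $\delta$ is $\theta$-discrete, and every elliptic representation arises in this way.

**Fact 4.1.1** ([D2, Thm. A], [D3]). *On $\mathcal H^*R\mathrm{Hom}_{GL_m(K')}(R\Gamma_c,\delta)$, for the Lubin–Tate tower, $N$ is bijective across the positive links and $u$ is bijective across the others.*

**Lemma 4.1.2.** *In $\overline{\mathcal D}$, consecutive isotypic parts of $T\delta$ are identified by $N$ at the positive links and by $u$ at the others. The same holds for the dual Hecke operator and the dual links.*

*Proof.* Here $\mathcal N'_\theta=\mathcal N_\theta$. By Proposition 3.3.2(1), the component of $\overline{\mathcal D}$ of degree $\pm1$ is generated by the unique irreducible representation $\rho$ of the division algebra with parameter $\Delta$. So we may test the maps with $\mathrm{Hom}^*_{\overline{\mathcal D}}(-,\rho)$.

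By Corollary 3.2.2 and [FS, IX.3], this gives $R\mathrm{Hom}(R\Gamma_c,\delta^\vee\boxtimes\rho)$, up to shift and twist. The two Hecke operators correspond to the Lubin–Tate tower and to its twist by $g\mapsto{}^tg^{-1}$. Now apply Fact 4.1.1, to $\delta^\vee$ and to $\delta$. ∎

### 4.2. Orthogonal and unitary groups

From now on $\mathbf G$ is the quasi-split form of $G$ and $J$. We normalize the tower so that $j^*Tj_!\pi=R\Gamma_c[d](d/2)\otimes^L_{G(K)}\pi$ [FS, IX.3]. Thus
$$H(\pi,\rho)=\mathrm{Hom}^*(j^*Tj_!\pi,\rho).$$

We use the following results on the correspondence of [Ar, Mo, KMSW, Is].

**(C1)** Its semisimplification is the Fargues–Scholze correspondence [DHKZ]. The same holds for inner forms of $GL_m$ [HKW]. The tempered representations with semisimple parameter $\varphi$ are exactly the $\pi_\epsilon$.

**(C2)** The Euler characteristic of $H(\pi_\epsilon,\pi_{\epsilon e_i})$ is $\pm\dim\phi_i$. This is [HKW, Thm. 1.0.2], paired with a discrete series by the Euler–Poincaré form [SS, III.4].

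**(C3)** Let $\phi^+$ be obtained from $\phi$ by replacing $\sigma\boxtimes S_{a-2}$ with $\sigma\boxtimes S_a\not\subset\phi$, where $a\ge3$. Then the part of the Jacquet module of $\pi^+_\epsilon$ with linear factor $\sigma|\cdot|^{(a-1)/2}$ is $\sigma|\cdot|^{(a-1)/2}\boxtimes\pi_\epsilon$ ([Xu], [MR, §3.4]).

**(C4)** Let $\delta,\pi$ have semisimple parameters $\Delta,\varphi$. Up to a unit, the composite of the standard intertwining operators between $\delta|\cdot|^s\rtimes\pi$ and $\delta^*|\cdot|^{-s}\rtimes\pi$ is the inverse of
$$\gamma(s,\Delta\otimes\varphi^\vee)\,\gamma(-s,\Delta^\vee\otimes\varphi)\,\gamma(2s,R\Delta)\,\gamma(-2s,R\Delta^\vee).$$
Here $R$ is $\mathrm{Sym}^2$ or $\mathrm{As}^{(-1)^n}$. This is the normalization of intertwining operators in the works cited; both sides depend only on cuspidal supports. Note that $R\sigma_i$ contains the trivial representation exactly when $a_i$ is even.

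**(C5)** Contragredience is trivial for $SO_{2n+1}$, and is induced by Galois conjugation for $U_n$ [MVW, Ch. 4].

### 4.3. Classification of the $\theta$-discrete representations

Write $\chi(X,Y)=\sum(-1)^i\dim\mathrm{Hom}^i(X,Y)$. Properly induced representations lie in the radical of this form, and the form vanishes identically when the centre is noncompact [SS, III.4].

**Lemma 4.3.1.** *A stability on no wall is regular.*

*Proof.* Otherwise some $\delta_1\boxtimes\dots\boxtimes\delta_k\boxtimes\pi_0$, with $k\ge1$, is $\theta$-discrete, and $\theta$ vanishes on the parameter $\Delta_t$ of each $\delta_t$.

By Lemma 3.3.1, no factor is a combination of properly induced representations. So each $\delta_t$ has the cuspidal support of an essentially discrete series, and $\pi_0$ has that of a tempered representation. Hence the $\Delta_t$ are segments, and
$$\varphi=\varphi_0\oplus\bigoplus_t(\Delta_t\oplus\Delta_t^*),$$
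where $\varphi_0$ is a sum of segments centred at $0$.

Replacing $\Delta_t$ by $\Delta_t^*$ if needed, write each as $\Delta_\sigma(b,a)$ with $|b|\le a$. Choose one with $a$ maximal. Consider the multiplicity of $\sigma|\cdot|^{(a-1)/2}$ minus that of $\sigma|\cdot|^{(a+1)/2}$. This difference is nonnegative on every summand above. On the chosen summand it is $1$, or $2$ if $b=-a$.

On $\varphi$, the difference is the multiplicity of $\sigma\boxtimes S_a$ in $\phi$, which is at most $1$. So $\sigma\boxtimes S_a\subset\phi$ and $|b|<a$. Then $\theta(\Delta_\sigma(|b|,a))=0$ puts $\theta$ on a wall. ∎

In particular, $\overline{\mathcal D}$ depends only on the chamber of $\theta$.

**4.3.2.** *Proof of Theorem A(1).* By (C1) and the Langlands classification, the $\pi_\epsilon$ span the Grothendieck group at $\varphi$ modulo induced representations. By Lemma 3.3.1 they are orthonormal for $\chi$, and so are the $\theta$-discrete representations. Hence each of the latter is congruent to some $\pm\pi_\epsilon$, with distinct labels $\epsilon$. It remains to show that there are at least $2^r$ of them.

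With the notation of Proposition 3.2.1, put $\Theta X=j^*Lj_!X$. If $Z$ has degree $0$ and $\theta_\psi>0$, then $L^{-1}\mathrm{Eis}_PZ$ is an Eisenstein series of negative degree. So $\Theta X$ is $\theta$-tempered by (2), and its constituents are $\theta$-discrete.

By (2) and (3), $\chi(C_1,j_!Y)$ is a sum of terms $\chi(Z,j_!r_{\bar P}Y)$ on proper Levi subgroups. Fact 3.1.3 reduces these to pairings between representations of groups with noncompact centre, so they vanish. Thus
$$\chi(\Theta X,\Theta Y)=\chi(X_1,j_!Y)=\chi(X,Y).$$
The $\Theta\pi_\epsilon$ are therefore $2^r$ orthonormal vectors in the span of the $\theta$-discrete representations. ∎

## 5. Cohomological realization of the correspondences

### 5.1. Multiplicity spaces

By Proposition 3.3.2, for $\theta$-discrete $\pi$ we have
$$T\pi=\bigoplus_\rho\rho\otimes M(\pi,\rho)\ \text{ in }\overline{\mathcal D},\qquad M(\pi,\rho)=\mathrm{Hom}^*_{\overline{\mathcal D}}(\rho,T\pi).$$
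By Corollary 3.2.2, $H(\pi,\rho)=M(\pi,\rho)^\vee$, compatibly with $W$ and $u$. We view the $\pi^\theta_\epsilon$ as the vertices of an $r$-cube, so that $\epsilon$ and $\epsilon e_i$ are *neighbours*.

**Lemma 5.1.1.**

1. *Up to sign, the Euler characteristics of $M(\pi^\theta_\epsilon,\pi^\theta_{\epsilon'})$ and of its isotypic parts are independent of $\theta$. In particular $\dim M(\pi^\theta_\epsilon,\pi^\theta_{\epsilon e_i})\ge\dim\phi_i$.*
2. *$M(\pi,\rho)\simeq M(\pi,\rho)^*$ as graded representations of $W$.*

*Proof.* The tower of the dual operator $T^\vee$ is the same tower with the two groups exchanged. So $H(\pi,\rho)$ and its isotypic parts are extension groups between representations of finite length over $J(K)$, and also over $G(K)$. Their Euler characteristics therefore vanish on induced representations in either variable. With Theorem A(1) and (C2), this gives (1).

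The same symmetry gives
$$H(\pi,\rho)=\mathrm{Hom}^*_{\overline{\mathcal D}}(T^\vee\rho^\vee,\pi^\vee)=M(\pi^\vee,\rho^\vee),$$
for the dual parameter and stability. Now apply (C5). In the unitary case, conjugation replaces the cocharacter by its Galois conjugate, so it conjugates the action of $W$. ∎

### 5.2. Induction near a wall

**5.2.1.** *Moves.* Let $\phi$ be discrete, possibly zero. Fix $\sigma$ and integers $0\le b<a$ of the parity allowed for $\sigma$, with $\sigma\boxtimes S_a\not\subset\phi$. We define a larger discrete parameter $\phi^+$.

- *Simple move.* If $b=0$ or $\sigma\boxtimes S_b\subset\phi$, replace $\sigma\boxtimes S_b$ by $\sigma\boxtimes S_a$. Put $\Delta_0=\Delta_\sigma(b,a)$.
- *Double move.* Otherwise, add both $\sigma\boxtimes S_a$ and $\sigma\boxtimes S_b$. Put $\Delta_0=\Delta_\sigma(-b,a)$.

In both cases $\varphi^+=\varphi\oplus\Delta_0\oplus\Delta_0^*$. The hyperplane $\theta(\Delta_0)=0$ is a wall for $\phi^+$ but not for $\phi$.

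Let $\theta_0$ be a *general* point of this hyperplane, meaning that it satisfies no further rational linear relation. Let $\theta$ be close to $\theta_0$ and off the hyperplane. Let $\Delta$ be the one of $\Delta_0,\Delta_0^*$ with $\theta(\Delta)<0$.

If $\Delta'\subset\Delta$ is proper and nonzero with $\theta_0(\Delta')=0$, generality gives $\theta(\Delta')\in\{0,\theta(\Delta)\}$. Then $\theta^\circ(\Delta')$ is positive in the first case and negative in the second. So §4.1 applies and defines $\delta$, and
$$\theta^\circ(\Delta')>0\ \Longrightarrow\ \theta(\Delta')\ge0.\tag{5}$$

Write $\overline{\mathcal D}$ for the quotient attached to $(\phi,\theta_0)$, and $\overline{\mathcal D}{}^+$ for that attached to $(\phi^+,\theta)$.

**Proposition 5.2.2.**

1. *$\mathrm{Eis}(j_!\delta\boxtimes-)$ descends to a functor $E:\overline{\mathcal D}\to\overline{\mathcal D}{}^+$.*
2. *$TE\pi$ has a filtration compatible with $W$ and $u$. Its graded pieces are $ET\pi$ and two* outer pieces*, with constituents those of $\Delta$ and of $\Delta^*$. In each outer piece, $N$ or $u$ is invertible across every link. At a link $e\ne\pm b$, it is $N$ if $\theta_0(\Delta_\sigma(e,a))>0$ and $u$ otherwise.*
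3. *For $\theta_0$-discrete $\pi$, the set $\Sigma(\pi)$ of simple constituents of $E\pi$ is nonempty. It has at most two elements, and exactly one for a simple move.*

*Proof.* Consider $\mathrm{Eis}(Y\boxtimes X)$, where $Y$ has parameter $\Delta$. If $X\in\mathcal N_{\theta_0}$, it lies in $\mathcal N_{\theta_0}\subset\mathcal N_\theta$, by transitivity and $\theta_0(\Delta)=0$. If $Y\in\mathcal N_\theta$, it lies in $\mathcal N'_\theta=\mathcal N_\theta$, by (5). So it descends in both variables, which proves (1).

Part (2) follows from Lemma 3.1.4(2), the last paragraph of the appendix, and Lemma 4.1.2.

For (3), put $I=\delta\rtimes\pi$ and $I'=\delta^*\rtimes\pi$. They have the same constituents, $E\pi=I$, and $I'\in\mathcal N_\theta$.

*Step 1: $I$ is reducible.* The product in (C4) has order $2m_0-m_1-m_{-1}$ at $s=0$, where $m_k$ is the total multiplicity of $|\cdot|^k$ in $\Delta_0\otimes\varphi^\vee$ and $R\Delta_0$.

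The contribution of $\Delta_0\otimes\varphi^\vee$ telescopes to $-1$ if $\sigma\boxtimes S_b$ is a nonzero summand of $\phi$, and to $0$ otherwise. In the first case, $R\Delta_0$ contributes nothing. In the second, counting pairs of exponents shows that it contributes
$$m_0=m_{-1}=\lfloor b/2\rfloor,\qquad m_1=\lfloor b/2\rfloor+1.$$
So the product has a simple pole, and the composite of the two intertwining operators vanishes at $s=0$.

Neither operator vanishes at $s=0$ [Wa, IV.1]. If $I$ were irreducible, their leading terms would be invertible, and the composite could not vanish.

*Step 2: Jacquet modules.* By the geometric lemma, the Jacquet modules of $I$ for maximal parabolics are glued from terms
$$(\delta_1\times\delta_3^*\times\tau)\boxtimes(\delta_2\rtimes\pi').$$
Here $\delta_1\boxtimes\delta_2\boxtimes\delta_3$ occurs in a Jacquet module of $\delta$, and $\tau\boxtimes\pi'$ in one of $\pi$. Factors may be empty.

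We have $\theta_0\ge0$ on $\delta_1$ and $\delta_3^*$, and $\theta_0>0$ on a nonempty $\tau$. By the discussion preceding (5), the only term with $\theta<0$ is $\delta\boxtimes\pi$, and it occurs once.

A term containing $\delta^*\boxtimes\pi$ has $\tau$ and $\delta_2$ empty and $\theta_0(\delta_1)=0$. By (4), $\delta_1$ is then empty or is cut off at a link $\pm b$ of $\Delta$. A simple move has no such link, and a double move has one. These terms are multiplicity free. So $\delta^*\boxtimes\pi$ occurs at most once, respectively twice.

*Step 3: conclusion.* Let $I_0$ be the constituent of $I$ whose Jacquet module contains $\delta\boxtimes\pi$. By the two adjunctions, it is the socle of $I$ and a quotient of $I'$.

The other constituents are $\theta$-tempered, hence $\theta$-discrete. So $I/I_0$ is semisimple, and it is nonzero by Step 1. Each of its summands is a quotient of $I$, so has $\delta^*\boxtimes\pi$ in its Jacquet module. Step 2 bounds their number.

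These summands lie in $\Sigma(\pi)$, by Proposition 3.2.1. Nothing else does, because $I_0\simeq\ker(I'\to I_0)[1]$ in $\overline{\mathcal D}{}^+$. ∎

**5.2.3.** *Top moves.* Suppose that $a$ exceeds every $c$ with $\sigma\boxtimes S_c\subset\phi$. Then $\tau=\sigma|\cdot|^{(a-1)/2}$ has multiplicity one in $\varphi^+$. So $A=F_\tau$ is an equivalence, with inverse $F_{\tau^*}$. By Lemma 5.1.1(2), $A$ and $A^{-1}$ induce the same permutation of the simple objects.

Each of $\tau,\tau^*$ occurs in just one graded piece of $TE\pi$. By Proposition 5.2.2(2), the multiplicity object of every constituent of an outer piece is therefore a shift of $A^{\pm1}E\pi$.

### 5.3. Absence of cancellation

**Proposition 5.3.1.** *The space $M(\pi^\theta_\epsilon,\pi^\theta_{\epsilon'})$ has dimension $\dim\phi_i$ if $\epsilon'=\epsilon e_i$, and is zero otherwise. Consequently all its degrees have the same parity.*

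*Proof.* By Lemma 5.1.1, the matrix of dimensions dominates the asserted one. The latter is irreducible, with row sums $\dim\phi$. By Perron–Frobenius, it suffices to show that the largest eigenvalue $\lambda$ of the former is at most $\dim\phi$. We use induction on $\dim\phi$.

If all $a_i=1$, then $T$ is a sum of $\dim\phi$ equivalences, and the bound holds.

Otherwise rename the parameter $\phi^+$. Choose $\sigma$ whose largest summand $\sigma\boxtimes S_a$ has $a\ge2$. Starting from a general point of the chamber, vary $\theta(\sigma|\cdot|^{(a-1)/2})$ until a wall is first reached. This exhibits the chamber as the result of a top move from a smaller parameter $\phi$.

Let $h$ be the positive function on simple objects, extended additively and invariantly under shifts, such that $h(TX)=\lambda h(X)$. It is unique up to a scalar, hence invariant under $A$. It is subadditive in triangles.

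Choose $\pi$ maximizing $h(E\pi)$, which is positive by Proposition 5.2.2(3). By 5.2.3 and the induction hypothesis,
$$\lambda\,h(E\pi)\le2\dim\Delta\cdot h(E\pi)+h(ET\pi)\le(2\dim\Delta+\dim\phi)\,h(E\pi).$$
So $\lambda\le\dim\phi^+$. ∎

### 5.4. The action of $W$ and of the Lefschetz operator

**Lemma 5.4.1.** *Consider a double top move, and put $m=\dim\sigma$. Assume that $(a-b)m$ exceeds the dimension of every summand of $\phi^+$ other than $\sigma\boxtimes S_a$. Then for each simple $\pi$:*

1. *$\Sigma(\pi)=\{\rho_1,\rho_2\}$ has two elements. The set of its neighbours is the disjoint union of $A\Sigma(\pi)$ and of the sets $\Sigma(\pi')$, where $\pi'$ runs over the neighbours of $\pi$.*
2. *$M(\rho_1,A\rho_1)$ has dimension $am$. The space $M(\rho_2,A\rho_1)$ has semisimplification $\Delta_\sigma(-b,b)$, with $N$ or $u$ bijective across each link as in Proposition 5.2.2(2). The same holds with the indices exchanged.*

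*Proof.* (1) Choose $\pi$ with $s=|\Sigma(\pi)|\le2$ maximal. In the $(r+2)$-cube, $\Sigma(\pi)$ has at least $sr+2$ neighbours. They are the constituents of $TE\pi$. So they lie in the stated union, which has at most $s+sr$ elements.

Therefore $s=2$, the union is disjoint, and $|\Sigma(\pi')|=2$ for all neighbours $\pi'$. Since the cube is connected, the argument applies to every $\pi$.

(2) Comparing lengths in the filtration gives
$$\dim\phi\cdot\mathrm{length}(E\pi)\le\sum_{\pi'}\dim M(\pi,\pi')\cdot\mathrm{length}(E\pi').$$
Summing over $\pi$ shows that equality always holds. So all multiplicities in $TE\pi$ are the sums of those in its graded pieces.

Let $n_1,n_2$ be the multiplicities of $\rho_1,\rho_2$ in $E\pi$. The space
$$Q=\mathrm{Hom}^*(A\rho_1,TE\pi)$$
is a sum of $n_1$ shifts of $M(\rho_1,A\rho_1)$ and $n_2$ shifts of $M(\rho_2,A\rho_1)$.

By (1), only the outer pieces contribute to $Q$. So $Q$ has multiplicity $2n_1$ along $\Delta_\sigma(-b,b)$, multiplicity $n_1$ along the rest of $\Delta_\sigma(-a,a)$, and no other constituents. At each link $e\ne\pm b$, the prescribed operator is bijective on both outer pieces. It is therefore bijective on $Q$ and on each summand of $Q$.

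By the definition of $A$, the extreme constituents occur once in $M(\rho_1,A\rho_1)$ and do not occur in $M(\rho_2,A\rho_1)$. Let $\alpha_1,\alpha_2$ be the multiplicities of these two spaces along $\Delta_\sigma(-b,b)$.

The first space has dimension $(a-b+\alpha_1b)m$. By Proposition 5.3.1 and the size assumption, this equals $am$. So $\alpha_1=1$, and then $n_1=\alpha_2n_2$. Exchanging the indices shows that $n_1$ divides $n_2$. Hence $\alpha_2=1$. ∎

**Proposition 5.4.2.** *For $\theta$-discrete $\pi$, the $r$ spaces $M(\pi,\pi')$, with $\pi'$ a neighbour of $\pi$, are $\phi_1^\theta,\dots,\phi_r^\theta$ in some order.*

*Proof.* Fix $i$, and put $\sigma=\sigma_i$ and $m=\dim\sigma$. Choose $a'>\dim\phi$ and $a''>2a'$, both of the parity of $a_i$. Put
$$\phi^+=\phi\oplus(\sigma\boxtimes S_{a'})\oplus(\sigma\boxtimes S_{a''}).$$

Take $\theta$ general in its chamber. Extend it generally to the new constituents, with $\theta(\Delta_\sigma(a_i,a'))$ very small. As $\theta(\sigma|\cdot|^{(a''-1)/2})$ varies, the walls $\theta(\Delta_\sigma(a',a''))=0$ and $\theta(\Delta_\sigma(a_i,a''))=0$ are then met consecutively. The chamber between them results from two double top moves:

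- from $\phi$, by adding $S_{a''}$ and $S_{a'}$;
- from the parameter obtained from $\phi$ by replacing $S_{a_i}$ with $S_{a'}$, by adding $S_{a''}$ and $S_{a_i}$.

Lemma 5.4.1 applies to both, with the same $A$.

Let $\Sigma(\pi)=\{\rho_1,\rho_2\}$ refer to the first move. Let $U$ be the union of the sets $\Sigma'$ for the second move. By Lemma 5.4.1(2), each $\rho\in U$ has a neighbour $\rho'$ such that $M(\rho,\rho')$ is a shift of $\phi_i^\theta$. Indeed, at each link the operator that is not prescribed vanishes for degree reasons.

We claim that $\Sigma(\pi)$ meets $U$. The set $U\cup AU$ is stable under passing to neighbours, so it is the whole cube. If $\rho_1\notin U$, then $A\rho_1$ lies in some $\Sigma'$. Its edge to $\rho_2$ has dimension $a'm$. The edges from $\Sigma'$ to $A\Sigma'$ have dimensions $a''m$ and $a_im$. So $\rho_2\notin A\Sigma'$, and Lemma 5.4.1(1) gives $\rho_2\in U$.

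Take $\rho\in\Sigma(\pi)\cap U$, and $\rho'$ as above. By dimensions, $\rho'\notin A\Sigma(\pi)$. So for the first move,
$$\mathrm{Hom}^*(\rho',TE\pi)\simeq\mathrm{Hom}^*(\rho',ET\pi).$$
The left side has a shift of $\phi_i^\theta$ as a direct summand. The right side is a sum of shifts of the spaces $M(\pi,\pi')$. Since $\phi_i^\theta$ is indecomposable under $W$ and $u$, the Krull–Schmidt theorem makes a shift of it a summand of some $M(\pi,\pi')$.

The $\phi_i^\theta$ are pairwise non-isomorphic, and their total dimension is that of the $r$ nonzero spaces $M(\pi,\pi')$. So each of these spaces is a shift of exactly one $\phi_i^\theta$. The shift is zero by Lemma 5.1.1(2). ∎

### 5.5. Proof of Theorem A

We know that $M(\pi^\theta_\epsilon,\pi^\theta_{\epsilon e_i})\simeq\phi_k^\theta$ for some $k$ with $\dim\phi_k=\dim\phi_i$. It remains to show that $k=i$, and for this it suffices to prove $\sigma_k=\sigma_i$.

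By Lemma 5.1.1(1) and the parity statement of Proposition 5.3.1, the constituents of this space do not depend on $\theta$. So we may work in the chamber of the discrete series.

Consider the simple move of (C3), for $\sigma=\sigma_i$. Take $\theta_0$ positive at all positive exponents except $(a-1)/2$. Then both chambers are those of the discrete series, and $\delta=\sigma|\cdot|^{(1-a)/2}$. By (C3) and Proposition 5.2.2(3), $\Sigma(\pi_\epsilon)=\{\pi^+_\epsilon\}$.

If $\tau$ is not of the form $\sigma_i|\cdot|^z$ with $z$ real, then $F_\tau E\pi\simeq EF_\tau\pi$. So such a $\tau$ occurs in $M(\pi_\epsilon,\pi_{\epsilon e_i})$ if and only if it occurs in $M(\pi^+_\epsilon,\pi^+_{\epsilon e_i})$.

Repeat this move, largest summand first, until every summand involving $\sigma_i$ has larger dimension than all the others. The $i$-th summand is then determined by its dimension, so no such $\tau$ occurs. Hence none occurred at the start, and $\sigma_k=\sigma_i$. Since $H=M^\vee$, Theorem A follows. ∎

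## Appendix: Hecke operators and Eisenstein series

We prove Lemma 3.1.4. For Borel subgroups, part (2) is [Ha, Thm. 6.1], following Braverman and Gaitsgory. The geometry below is that of [FS, IX.7].

Let $I$ be a finite set, and let $V$ be a representation of $({}^L\mathbf G)^I$ with Satake sheaf $\mathcal S_V$. By base change, $T_V\mathrm{Eis}_PZ$ is the direct image with proper support of $Z\otimes\mathrm{IC}_{\mathrm{Bun}_P}\otimes\mathcal S_V$ from
$$\mathrm{Bun}_P\times_{\mathrm{Bun}_{\mathbf G}}\mathrm{Hck}^I_{\mathbf G}.$$
Over $\mathrm{Bun}_P$ this stack is a twisted Beilinson–Drinfeld Grassmannian. The semi-infinite orbits of $P$ [FS, VI.3] stratify it by the parts of $\mathrm{Hck}^I_P$ of fixed total degree. Only finitely many strata meet the support of $\mathcal S_V$, so excision gives a finite filtration.

On each stratum, the map to $\mathrm{Bun}_{\mathbf G}$ factors through
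$$g:\mathrm{Hck}^I_P\longrightarrow\mathrm{Hck}^I_M\times_{\mathrm{Bun}_M}\mathrm{Bun}_P,$$
which retains the modified $P$-bundle. The sheaf $Z\otimes\mathrm{IC}_{\mathrm{Bun}_P}$ is a pullback along $g$.

The map $g$ is a twisted form of $\mathrm{Gr}_P\to\mathrm{Gr}_M$. So $g_!\mathcal S_V$ is the pullback of the constant term of $\mathcal S_V$. This is $\mathcal S_{V|\hat M}$, with the shift and cyclotomic twist attached to $2\rho_{\mathbf G}-2\rho_M$ [FS, VI.7, IX.7.1]. That shift and twist are absorbed by the change of $\mathrm{IC}_{\mathrm{Bun}_P}=\delta_P^{1/2}[\dim\mathrm{Bun}_P]$ under modification, as for normalized induction in [FS, IX.7.3]. This proves (2).

The construction is functorial in $V$, equivariant for $W_K^I$, and compatible with fusion, since the stratification and the constant term are [FS, VI.9].

Functions on the space of cocycles are generated by matrix coefficients, and $\hat{\mathbf G}$ is linearly reductive. So every endomorphism of $\mathcal V$ on a component of the parameter stack is a sum of composites of $\hat{\mathbf G}$-linear maps and elements of groups $W_K^I$. It therefore lifts to the filtered object, and acts on the associated graded through its restriction to the parameters of $M$.

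For $V$ trivial this proves (1); compare [Ta, Thm. 2]. For (3), apply it to the idempotent defining the line bundle, approximated modulo a high power of the maximal ideal. The restriction of the line bundle has a single central weight, so exactly one graded piece survives.

Finally, let $V$ be the standard representation of an orthogonal or unitary group. A modification is given by a line in a fibre of the bundle, and $u$ is the cup product with the Chern class of this line. Cup product respects the excision filtration. For a maximal parabolic, the three strata record the first step of the flag that contains the line. On each stratum the line maps isomorphically onto the tautological line of the corresponding factor of $M$. So $u$ induces the Lefschetz operators of these factors on the graded pieces. ∎
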